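\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,{\rm d}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\mathop{\rm Re}}
\renewcommand{\div}{\mathop{\rm div}}
\newcommand{\diag}{\mathop{\rm diag}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

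\title{Interaction of viscous vortices on nearly diffusive time scales}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the two-dimensional Navier-Stokes equation with viscosity $\nu$, when the initial vorticity consists of $N$ point vortices of arbitrary circulations. We prove that, as long as the vortex centers stay at distance at least $d$ from each other, the solution is a superposition of Lamb-Oseen vortices up to an error $O(\nu t/d^2)$, for all times $t\le d^2\nu^{-1}(\log{\rm Re})^{-A}$. Here ${\rm Re}$ is the Reynolds number and $A$ is a universal constant. No symmetry or stability of the point vortex motion is assumed, and the separation condition holds automatically if $N=2$ or if the circulations have the same sign. The proof rests on the adiabatic invariance of the wave action of the vortex cores. For the vortex dipole, a separate nonlinear argument removes the logarithm and covers the whole diffusive time scale, at every Reynolds number.
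\end{abstract}

\section{Introduction}\label{sec1}

A planar flow at high Reynolds number tends to organize itself into a few concentrated vortices, which move around each other for a long time before some of them merge \cite{MW}. Two time scales govern this regime. If the vortices have total strength $|\alpha|$ and mutual distances of order $d$, the configuration changes on the turnover time $d^2/|\alpha|$, whereas the cores need the diffusive time $d^2/\nu$ to reach each other. The ratio of these times is the Reynolds number $|\alpha|/\nu$. In between, each core is expected to remain almost Gaussian, with a small elliptical deformation dictated by the current positions of the other vortices. Our aim is to justify this picture for arbitrary configurations, on almost the whole range of times where it can hold.

We use the vorticity formulation of the Navier-Stokes equations,
\begin{equation}\label{V}
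 \partial_t\omega+u\cdot\nabla\omega=\nu\Delta\omega,\qquad u=K*\omega,\qquad K(x)=\frac{x^\perp}{2\pi|x|^2},\qquad x\in\R^2,
\end{equation}
where $x^\perp=(-x_2,x_1)$. For any finite initial measure, \eqref{V} has a unique global solution that is bounded in $L^1$ \cite{GG}. A single Dirac mass $\alpha\delta_0$ produces the Lamb-Oseen vortex $\alpha G_t$, where
\[
 G_t(x)=\frac1{\nu t}\,G\Bigl(\frac{x}{\sqrt{\nu t}}\Bigr),\qquad G(\xi)=\frac1{4\pi}e^{-|\xi|^2/4}.
\]
For several Dirac masses, one expects Lamb-Oseen vortices whose centers approximately follow the Helmholtz-Kirchhoff system
\begin{equation}\label{PV}
 z_i'=X_i(z):=\sum_{j\ne i}\alpha_jK(z_i-z_j).
\end{equation}
The known results fall into three groups.

\medskip\noindent{\bf 1)} {\em General configurations.} After the work of Marchioro \cite{Ma} on concentrated data, Gallay \cite{Ga} proved the Lamb-Oseen approximation, with the error $O(\nu t/d^2)$, on any fixed time interval on which \eqref{PV} has no collision. Ceci and Seis \cite{CS} obtained Wasserstein estimates for $O(\log(|\alpha|/\nu))$ turnover times. To our knowledge, this logarithmic scale has not been exceeded for general viscous configurations; see the discussion in \cite{DD}. For the Euler equation, Meyer \cite{Me} proved longer confinement of nearly circular vortices, as long as they remain separated.

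\medskip\noindent{\bf 2)} {\em Relative equilibria.} The approximation holds for $(|\alpha|/\nu)^s$ turnover times, for any $s<1$, in the case of a dipole (Dolce and Gallay \cite{DG}), of a general pair (Zhang and Zhang \cite{ZZ}), and of polygonal crystals (Dolce and Donati \cite{DD}). These proofs use the rigidity of the motion. The endpoint $s=1$ is left open there, even for the dipole.

\medskip\noindent{\bf 3)} {\em Self-similar triangles.} Nguyen \cite{Ng} follows a self-similar collapse up to a time $O(\nu^s)$ before the collision, for any $s<1$. Dolce and Tirotta \cite{DT} treat collapsing and expanding triangles. In the expanding case the distances grow as fast as the cores, and they reach exponentially long times, a regime that we do not consider.

\medskip
Dolce and Gallay \cite[Section~1]{DG} ask whether, for separated vortices, the approximation persists as long as $\nu t\ll d^2$. We give a positive answer up to a logarithmic factor for all configurations, and without any loss for the dipole.

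\section{The viscous $N$-vortex solution over long times}\label{sec2}

Fix $N\ge2$, distinct points $x_1,\dots,x_N$, and nonzero circulations $\alpha_1,\dots,\alpha_N$. Set $|\alpha|=\sum|\alpha_i|$, and let $\omega$ be the solution of \eqref{V} with initial data $\sum\alpha_i\delta_{x_i}$. We start from the following known facts.

\begin{lemma}[\cite{GG,GGL,Ga}]\label{dec}
One has $\omega=\sum\alpha_i\rho_i$, where $\rho_i(\cdot,t)$ is the probability density solving $\partial_t\rho_i+u\cdot\nabla\rho_i=\nu\Delta\rho_i$ with initial data $\delta_{x_i}$. For fixed $\nu$, there is $K_0$ such that $\rho_i\le K_0(\nu t)^{-1}e^{-|x-x_i|^2/(5\nu t)}$, and $\|\rho_i-G_t(\cdot-x_i)\|_{L^1}\to0$ as $t\to0$. Moreover $\rho_i$ is dominated by $G_t$, in the sense that
\begin{equation}\label{dom}
 \int_E\rho_i\dd x\le1-e^{-|E|/(4\pi\nu t)}\qquad\hbox{for every measurable set }E.
\end{equation}
In particular $\|\rho_i\|_{L^q}\le\|G_t\|_{L^q}$ for $1\le q\le\infty$.
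\end{lemma}

Inequality \eqref{dom} is the symmetrization estimate of \cite[Section~4]{GGL}, applied from a time $s>0$ that is then sent to zero. We define the centers and the profiles of the vortices by
\[
 Z_i(t)=\int x\rho_i(x,t)\dd x,\qquad \bar w_i(\xi,t)=\nu t\,\rho_i\bigl(Z_i(t)+\sqrt{\nu t}\,\xi,t\bigr).
\]
We write $Z_{ij}=Z_i-Z_j$ and $\|w\|_{L^1_p}=\int(1+|\xi|)^p|w|\dd\xi$, and we denote by $(r,\theta)$ the polar coordinates of $\xi$.

\begin{theorem}[Gallay \cite{Ga}]\label{gal}
Suppose that the solution of \eqref{PV} with data $(x_i)$ exists on $[0,T]$, with minimal distance $d>0$. For each $p$ there is $C$, depending on $T$ and on the data, such that $\|\bar w_i(t)-G\|_{L^1_p}\le C\nu t/d^2$ on $(0,T]$ for all small $\nu$.
\end{theorem}

In \cite{Ga} this is proved in $L^2(e^{\beta|\xi|/4}{\rm d}\xi)$, for profiles centered on a regularization of \eqref{PV}. Those centers are therefore within $O((\nu t)^{3/2})$ of the $Z_i$, which gives the form above. Our main result removes the dependence of the constant on $T$.

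\begin{theorem}\label{main}
There is a universal constant $A>0$ with the following property. Given $(\alpha_i)$, $(x_i)$ and $p\ge0$, there exist $\nu_0,C>0$ such that, if $\nu\le\nu_0$ and if $T,d>0$ satisfy
\begin{equation}\label{hyp}
 \min_{0\le t\le T}\,\min_{i\ne j}|Z_{ij}(t)|\ge d,\qquad \frac{\nu T}{d^2}\le\Bigl(\log\frac{|\alpha|}\nu\Bigr)^{-A},
\end{equation}
then for all $i$ and all $t\in(0,T]$,
\begin{equation}\label{concl}
 \|\bar w_i(t)-G\|_{L^1_p}\le C\,\frac{\nu t}{d^2},\qquad |Z_i'(t)-X_i(Z(t))|\le C\,\frac{|\alpha|}d\Bigl(\frac{\nu t}{d^2}\Bigr)^2.
\end{equation}
If in addition $t\ge d^2/|\alpha|$, then
\begin{equation}\label{refined}
 \|\bar w_i(t)-G-\nu t\,\cW_i\|_{L^1_p}\le\frac{C}{\log(|\alpha|/\nu)}\,\frac{\nu t}{d^2},\qquad
 \cW_i=\frac{{\sf a}(r)}{4\pi}\sum_{j\ne i}\frac{\alpha_j}{\alpha_i}\,\frac{\cos2(\theta-\theta_{ij})}{|Z_{ij}|^2},
\end{equation}
where $\theta_{ij}$ is the argument of $Z_{ij}(t)$, and ${\sf a}\not\equiv0$ is the universal profile defined in \eqref{adef}.
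\end{theorem}

The term $\cW_i$ is the elliptical deformation computed in \cite{Ga}. Its presence shows that the rate $\nu t/d^2$ cannot be improved in general.

The theorem concerns the actual centers $Z_i$. Over such long times they cannot be expected to stay close to a single solution of \eqref{PV}, since that system may be chaotic. By \eqref{concl} they form an accurate pseudo-orbit, and on a fixed time interval Gronwall's lemma gives back Theorem~\ref{gal}. The constants do not depend on $d$. Thus, for bounded $T$, the profiles remain Gaussian through any close encounter in which the distances exceed $\nu^{1/2}$ by a suitable power of the logarithm.

In two important cases the separation condition can be dropped.

\begin{corollary}\label{cor}
If $N=2$, or if all $\alpha_i$ have the same sign, there is $d>0$ depending only on $(\alpha_i)$ and $(x_i)$ such that, for small $\nu$, the conclusions of Theorem~\ref{main} hold with $T=d^2\nu^{-1}(\log(|\alpha|/\nu))^{-A}$.
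\end{corollary}

The natural statement would have a small constant in place of the logarithmic factor in \eqref{hyp}. We do not prove this for general configurations, and we have not tried to optimize $A$. It is not clear that the logarithm can always be removed: a chaotic strain may heat the cores at a rate that is exponentially small in the aspect ratio, but independent of $\nu$. For the dipole we obtain the full statement.

\begin{theorem}\label{dip}
There is a universal constant $C$ such that, for all $\alpha,d,\nu>0$, the solution of \eqref{V} with initial data $\alpha\delta_{(d/2,0)}-\alpha\delta_{(-d/2,0)}$ satisfies, for all $t>0$,
\[
 \inf_{y\in\R}\ \bigl\|\omega(t)-\alpha G_t(\cdot-(d/2,y))+\alpha G_t(\cdot-(-d/2,y))\bigr\|_{L^1}\le C\alpha\,\frac{\nu t}{d^2}.
\]
\end{theorem}

We now describe the proofs. In Section~\ref{sec3} we build an approximate solution whose residual is smaller than any power of $\nu$. Two features distinguish it from the expansions in \cite{Ga,DG}. Each profile is a radial function composed with an area-preserving map. Also, the centers are tied to the true ones by a weak feedback, as for an observer in control theory \cite{Lu}, which neutralizes the instabilities of \eqref{PV}.

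The remainder is controlled in Section~\ref{sec4}. The works on relative equilibria use Arnold's energy, which is no longer almost conserved when the configuration changes shape. We use the wave action instead, that is, the energy divided by the frequency. It is an adiabatic invariant, because a gap separates the positive frequencies of the cores from the negative ones. This mechanism is classical in mechanics and in linear adiabatic theory \cite{BGG,Ne}. Here it takes the form of a Fourier multiplier in time.

Theorem~\ref{dip} is proved in Section~\ref{sec5} by an independent argument. Some auxiliary proofs are collected in Section~\ref{app}.

\section{Construction of an approximate solution}\label{sec3}

\subsection{Rescaling and preliminary results}

By scaling we assume $|\alpha|=d=1$, and we set $\eps=\sqrt{\nu t}$. Constants $C$ may depend on the data and on $p$. Since $d$ does not exceed the initial distances, Theorem~\ref{gal} gives the first bound in \eqref{concl} for $t\le c_*$, with constants $c_*\in(0,1)$ and $C$ independent of $d$. The second bound in \eqref{concl} always follows from the first:

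\begin{lemma}\label{cent}
If at some time $\eps\le1$, $|Z_{ij}|\ge1$ and $\|\bar w_i-G\|_{L^1_3}\le C\eps^2$ for all $i\ne j$, then $|Z_i'-X_i(Z)|\le C'\eps^4$.
\end{lemma}

The proof is given in Section~\ref{app}. We assume from now on that $T>c_*$. We shall often use the inequality $\|K*f\|_{L^\infty}\le C\|f\|_{L^1}^{1/2}\|f\|_{L^\infty}^{1/2}$.

Let $P_0$ be the angular average and $P_{\ne}=1-P_0$. A function is called \emph{nonradial} if its angular average vanishes. With $\Delta^{-1}=\frac1{2\pi}\log|\cdot|\,*$, we define
\[
 \Psi=\Delta^{-1}G,\qquad \Omega=\frac{\Psi'}r=\frac{1-e^{-r^2/4}}{2\pi r^2},\qquad b_0=\frac G2,\qquad h=\frac{b_0}\Omega=\frac{r^2/4}{e^{r^2/4}-1},
\]
and $\cA\vartheta=\Omega\vartheta+\Delta^{-1}(b_0\vartheta)$. The operator $\cA$ is symmetric for the weight $b_0$, and $\cA\xi_1=\cA\xi_2=0$. The following coercivity property is essentially due to Gallay and \v Sver\'ak \cite{GS}. A short proof is included in Section~\ref{app}.

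\begin{lemma}\label{spec}
There are $c>0$ and $\theta_0<1$ such that:
\begin{itemize}
\item[(a)] $\int b_0\vartheta\,\cA\vartheta\ge c\int b_0\Omega\vartheta^2$ if $\vartheta$ is nonradial and $\int b_0\xi\vartheta=0$;
\item[(b)] $\int h\phi^2\le\theta_0\int|\nabla\phi|^2$ if $\phi$ is orthogonal in $L^2(h\,{\rm d}\xi)$ to $1,\partial_1\Psi,\partial_2\Psi$.
\end{itemize}
\end{lemma}

In particular, we can define the profile appearing in \eqref{refined} by
\begin{equation}\label{adef}
 {\sf a}(r)\cos2\theta=b_0\,\cA^{-1}(r^2\cos2\theta).
\end{equation}

Our parameters are
\[
 L=\log(1/\nu),\qquad \delta=L^{-(A-1)/6},\qquad n=\lceil L\rceil,\qquad M=12n,\qquad \ell=M/\delta,\qquad \gamma=1/(4\ell).
\]
We write $a\lesssim b$ if $a\le L^{C}b$ for small $\nu$, with a universal exponent $C$ that \emph{does not depend on $A$}. We choose $A$ so large that $L^C\delta^{1/2}\le 1/L$ for each of the finitely many exponents that occur. A quantity is \emph{negligible} if it is $O(\nu^q)$ for every $q$. Examples are $e^{-cL^2}$ and $(C/L)^{cn}$. The disk $\{|\xi|<\varrho\}$ is denoted by $D_\varrho$.

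We use the fast time $\sigma=\nu^{-1}\log t$, and a dot denotes $\partial_\sigma=\eps^2\partial_t$. Let $\sigma_T=\nu^{-1}\log T$ and $I=(-\infty,\sigma_T+1/\nu]$. By \eqref{hyp}, $\eps\le\delta^3$ on $I$. For $\sigma>\sigma_T$ we replace $Z_i(\sigma)$ by $Z_i(\sigma_T)$. Since $|u|\le C/\eps$, we have
\begin{equation}\label{Zb}
 |\dot Z_i|\le C\delta^3,\qquad |Z_{ij}|\ge1\qquad\hbox{on }I.
\end{equation}
The construction uses no other information on the true solution.

Given curves $z_i(\sigma)$, we write $\rho_i=\eps^{-2}w_i((x-z_i)/\eps,\sigma)$. Then $0\le w_i\le\frac1{4\pi}$ and
\begin{equation}\label{weq}
 \dot w_i+U_i\cdot\nabla w_i=\nu\cL w_i,\qquad U_i=\sum_j\alpha_j(K*w_j)\Bigl(\xi+\frac{z_{ij}}\eps\Bigr)-\frac{\dot z_i}\eps,
\end{equation}
where $\cL=\Delta+\frac12\xi\cdot\nabla+1$.

The feedback uses a smooth probability density $k$, supported in $[0,\ell]$, such that $\|k^{(l)}\|_{L^1}\le(C\delta)^l$ for $l\le M+1$. To obtain it, convolve $M+1$ normalized indicator functions with a mollifier. The equation $\dot e+\gamma k*e=a$ has, for bounded $a$, a unique bounded solution, and
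\begin{equation}\label{delay}
 \sup_{\sigma'\le\sigma}|e|\le\frac2\gamma\sup_{\sigma'\le\sigma}|a|,\qquad |i\tau+\gamma\hat k(\tau)|\ge\frac\gamma2\quad\hbox{if }\ {\rm Im}\,\tau\le0.
\end{equation}
For the first bound, write $\dot e+\gamma e=a+\gamma(e-k*e)$ and use $|e-k*e|\le\ell\sup|\dot e|$. For the second, note that $|\hat k-1|\le\frac12$ if $|\tau|\le2\gamma$, and $|\hat k|\le1$ in all cases.

\subsection{Norms and deformed coordinates}

For $m\le M$ and a function $a(\xi,\sigma)$, we set
\[
 [a]_m=\sum_{j+l\le m}\frac{M^{-j}\delta^{-l}}{j!\,l!}\,\sup|\nabla_\xi^j\partial_\sigma^la|.
\]
The supremum is over $D_{3L}\times I$ unless stated otherwise, and $\nabla^j_\xi$ is measured as a multilinear form. These norms have the following properties, uniformly in $m$.

\begin{itemize}
\item[(N1)] $[aa']_m\le[a]_m[a']_m$, \ $[\nabla a]_{m-1}\lesssim[a]_m$, \ $[\dot a]_{m-1}\lesssim\delta[a]_m$, and $[\eps]_M\le2\delta^3$.
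\item[(N2)] The norms are invariant under rotations. Hence $P_0$ is bounded, and so is $\partial_\theta^{-1}$ on nonradial functions. For radial $a$, the formula $r^{-1}\partial_ra=\int_0^1(\Delta a)(s\xi)s\dd s$ gives $[r^{-1}\partial_ra]_{m-2}\lesssim[a]_m$.
\item[(N3)] If $\Phi(\cdot,\sigma)$ maps $D_{3L}$ into itself and $[\Phi-{\rm id}]_m\le M^{-2}$, then $[a\circ\Phi]_m\le3[a]_m$. Indeed, composing the majorant series replaces the radius $M^{-1}$ by $M^{-1}+M^{-2}$, and $(1+1/M)^m\le3$.
\item[(N4)] The functions $G,h,\Psi,\Omega^{\pm1}$ are holomorphic in a complex strip. By Cauchy's estimates their norms are $\lesssim1$, and $|\nabla^jG|+|\nabla^jh|\le C^{j+1}j!\,e^{-r^2/5}$. Consequently $[\Delta^{-1}a]_m\lesssim[a]_m$ if $a$ is supported in $D_{3L}$. When $[a]_m$ is taken over $\R^2$, we also have $[\Delta^{-1}(Ga)]_m\lesssim[a]_m$, and $[\nabla\Delta^{-1}(ha)]_m\le C[a]_m$ on all of $\R^2$.
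\item[(N5)] There are radial cutoffs $c_\varrho$, equal to $1$ on $D_\varrho$ and supported in $D_{\varrho+2}$, with $[c_\varrho]_M\le C$. They are obtained by convolving an indicator function with $M$ radial mollifiers of width $1/M$.
\end{itemize}

\begin{lemma}\label{inv}
Let $g$ be nonradial and supported in $D_{L+2}$. There is a unique pair $(\vartheta,V)$, with $V\in\R^2$ and $\vartheta\in L^2(b_0\Omega\,{\rm d}\xi)$ nonradial, such that
\[
 \alpha_i\cA\vartheta-V^\perp\cdot\xi=g,\qquad \int b_0\xi\vartheta=0.
\]
It satisfies $[\vartheta]_m+[V]_m\lesssim[g]_m$, and $|\vartheta|\le C(1+r)^3[g]_0$ on $\R^2$.
\end{lemma}

\begin{proof}
Existence and uniqueness follow from Lemma~\ref{spec}(a) and the Lax-Milgram theorem, with $V^\perp=-\int b_0\xi g$. We also get $\|\psi\|_{L^\infty}\le C\|g\|_{L^\infty}$ for $\psi=\Delta^{-1}(b_0\vartheta)$, and the same bound for each $\sigma$-derivative. With $\tilde g=(g+V^\perp\cdot\xi)/\alpha_i$, we have $\vartheta=(\tilde g-\psi)/\Omega$ and $\Delta\psi=h(\tilde g-\psi)$. Taking norms over $\R^2$, we deduce from (N4) that
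\[
 [\psi]_m\le C[g]_m+M^{-1}[\nabla\psi]_{m-1}\le C[g]_m+CM^{-1}[\psi]_m .
\]
The last term is finite by elliptic regularity, and can be absorbed.
\end{proof}

Let $\{f,g\}=\nabla^\perp f\cdot\nabla g$. Given a compactly supported function $\chi_i(\xi,\sigma)$, let $\Phi_i^s$ be the flow of $\nabla^\perp\chi_i$ at frozen $\sigma$, and let $\Phi_i=\Phi_i^1$. This map preserves area, and the variation of constants formula gives
\[
 (D\Phi_i)^{-1}\dot\Phi_i=\nabla^\perp\Sigma_i,\qquad \Sigma_i=\int_0^1\dot\chi_i\circ\Phi_i^s\dd s.
\]
We put $\cL_ia=(\cL(a\circ\Phi_i^{-1}))\circ\Phi_i$. We look for approximate profiles of the form
\[
 W_i=F_i\circ\Phi_i^{-1},\qquad F_i=G(1+f_i),\qquad f_i\hbox{ radial},
\]
in a frame moving with an approximate velocity $V_i(\sigma)\approx\dot z_i/\eps$. Let $b_i=-r^{-1}\partial_rF_i$, so that $\{a,F_i\}=b_i\partial_\theta a$. In the deformed coordinates, the stream function and the residual of this approximation to \eqref{weq} are
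\begin{equation}\label{Hdef}
 \cH_i=\Bigl(\sum_j\alpha_j(\Delta^{-1}W_j)(\cdot+z_{ij}/\eps)+V_i^\perp\cdot\xi\Bigr)\circ\Phi_i-\Sigma_i,\qquad
 R_i=\dot F_i+b_i\partial_\theta\cH_i-\nu\cL_iF_i.
\end{equation}

\subsection{Approximation beyond all orders}

We identify $\R^2$ with $\mathbb C$ when writing quotients of vectors.

\begin{proposition}\label{approx}
There exist $z_i,V_i,\chi_i,f_i$, defined for $\sigma\in I$, with $\chi_i$ supported in $D_{2L+2}$ and with the following properties. The norms of $f_i$ are taken over $\R^2$.
\begin{itemize}
\item[(i)] $[\eps^{-2}\chi_i]_{2n}+[\eps^{-2}f_i]_{2n}\lesssim1$, \ $[1/z_{ij}]_{2n}\le C$, \ $|V_i|\lesssim\eps$, and $|z_i-Z_i|\lesssim\delta^2$.
\item[(ii)] On $D_L$, the quantity $G^{-1}R_i$ is negligible, $|\dot b_i/b_i|\lesssim\nu\delta$, and $|\nabla^\perp\cH_i-\Omega_i\xi^\perp|\lesssim\nu\delta$. Here $\Omega_i(r,\sigma)$ is radial and $[\Omega_i-\alpha_i\Omega]_n\lesssim\delta^6$.
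\item[(iii)] $\dot z_i=\eps V_i+\gamma k*\bigl(Z_i-z_i-\eps\int\xi W_i\bigr)$, up to $\eps^2$ times a negligible quantity.
\item[(iv)] $\|W_i-G-\eps^2\cW_i\|_{L^1_p}\lesssim\delta\eps^2$.
\end{itemize}
\end{proposition}

\begin{proof}
{\bf Step 1:} {\sl A fixed point problem.} Write $z_i=k*Z_i+\delta\zeta_i$ and $V_i=\eps X_i(z)+V_i'$. The unknown is $\mathbf x=(\chi_i,f_i,V_i',\zeta_i)_i$, where $\chi_i$ is nonradial and $\int Gf_i=0$. We use the norm
\[
 |\mathbf x|_m=\sum_i\Bigl([\eps^{-2}\chi_i]_m+[\eps^{-2}f_i]_m+[\eps^{-2}V_i']_m+[\zeta_i]_m\Bigr),
\]
and we work in the ball $|\mathbf x|_m\le\delta^{-1/2}$. By \eqref{Zb} we have $|Z_i-k*Z_i|\lesssim\delta^2$, and the derivative terms in $[k*Z_i]_M$ add up to $\lesssim\delta^2$. Hence $[1/z_{ij}]_m\le C$ in the ball.

Let $\kappa_{ij}(\xi)=\frac1{2\pi}\Re\bigl(\log(1+\eps\xi/z_{ij})-\eps\xi/z_{ij}\bigr)$, and
\[
 \cH_i^\flat=\alpha_i(\Delta^{-1}W_i)\circ\Phi_i+\sum_{j\ne i}\alpha_j\int\kappa_{ij}\bigl(\Phi_i(\xi)-\Phi_j(\eta)\bigr)(c_LF_j)(\eta)\dd\eta+V_i'^\perp\cdot\Phi_i-\Sigma_i.
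\]
The term $\eps X_i(z)$ in $V_i$ cancels the linear part of the potential of the other vortices. Also $\int F_j=1$, and $(1-c_L)F_j$ is negligible in $L^1\cap L^\infty$. Thus $\nabla(\cH_i-\cH_i^\flat)$ is negligible on $D_{3L}$. Next we set
\[
 q_i=G^{-1}P_0(\cL_i-\cL)F_i,\qquad \cH_i^\sharp=\partial_\theta^{-1}\bigl(b_i^{-1}P_{\ne}(\cL_i-\cL)F_i\bigr),\qquad \cO=\Delta-\tfrac12\xi\cdot\nabla .
\]
Since $\cL(Gf)=G\cO f$, the residual is
\begin{equation}\label{res}
 R_i=G\bigl(\dot f_i-\nu\cO f_i-\nu q_i\bigr)+b_i\partial_\theta\bigl(P_{\ne}\cH_i^\flat-\nu\cH_i^\sharp\bigr)+b_i\partial_\theta(\cH_i-\cH_i^\flat).
\end{equation}
Finally, let
\[
 \cN_i=P_{\ne}\cH_i^\flat-\nu\cH_i^\sharp+\alpha_i\cA\partial_\theta\chi_i-V_i'^\perp\cdot\xi .
\]
We define $\mathbf x^+=\cT\mathbf x$ by the equations
\begin{align}
 &\alpha_i\cA\vartheta_i-(V_i'^{+})^\perp\cdot\xi=c_L\cN_i,\qquad \chi_i^+=c_{2L}\,\partial_\theta^{-1}\vartheta_i,\label{it1}\\
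 &\dot f_i^+-\nu\cO f_i^+=\nu q_i,\label{it2}\\
 &\delta\bigl(\dot\zeta_i^++\gamma k*\zeta_i^+\bigr)=\eps V_i-k*\dot Z_i+\gamma k*\Bigl(Z_i-k*Z_i-\eps\int\xi W_i\Bigr).\label{it3}
\end{align}
We solve \eqref{it1} by Lemma~\ref{inv} and \eqref{it3} by \eqref{delay}. For \eqref{it2} we take
\[
 \eps^{-2}f_i^+(\sigma)=\int_0^\infty e^{-s}e^{s\cO}(\eps^{-2}q_i)(\sigma-s/\nu)\dd s.
\]
The Ornstein-Uhlenbeck semigroup is a contraction in $L^\infty$ and satisfies $\nabla e^{s\cO}=e^{-s/2}e^{s\cO}\nabla$. Therefore $[\eps^{-2}f_i^+]_m\le[\eps^{-2}q_i]_m$. Moreover $\int Gf_i^+=0$, because $\int Gq_i=0$.

\medskip\noindent{\bf Step 2:} {\sl Contraction with loss of derivatives.} We claim that, for $\mathbf x,\tilde{\mathbf x}$ in the ball,
\begin{equation}\label{contr}
 |\cT0|_{M-10}\lesssim1,\qquad |\cT\mathbf x-\cT\tilde{\mathbf x}|_{m-10}\lesssim\delta\,|\mathbf x-\tilde{\mathbf x}|_m.
\end{equation}
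The equation $\Phi_i^s={\rm id}+\int_0^s\nabla^\perp\chi_i\circ\Phi_i^{s'}{\rm d}s'$ and (N3) give $[\Phi_i^s-{\rm id}]_{m-1}\lesssim[\chi_i]_m\lesssim\delta^5$ for $|s|\le1$. Differentiating the same equation shows that the first two differentials of $\chi_i\mapsto\Phi_i^s$ are $\lesssim1$, each at the cost of one more derivative.

Since $\det D\Phi_i=1$, the coefficients of $G^{-1}(\cL_i-\cL)G$ are polynomials in $\xi$ and in the derivatives of order at most two of $\Phi_i-{\rm id}$. They vanish where $\Phi_i={\rm id}$ locally. The factor $b_0/b_i=(1+f_i-2r^{-1}\partial_rf_i)^{-1}$ is given by a Neumann series. By (N1)--(N5), the quantities $(\Delta^{-1}W_i)\circ\Phi_i$, $q_i$, $\cH_i^\sharp$ and $\int\xi W_i$ are therefore $C^2$ functions of $(\chi_i,f_i)$, with differentials $\lesssim1$ and a loss of at most ten derivatives. These operations act at fixed $\sigma$, so the factors $\eps^2$ can be pulled out of Taylor's formula. We now examine each term.

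\begin{itemize}
\item The linear part of $(\Delta^{-1}W_i)\circ\Phi_i$ at $(\chi_i,f_i)=0$ is $-\cA\partial_\theta\chi_i+\Delta^{-1}(Gf_i)$. Its nonradial part cancels in $\cN_i$, and the remainder is quadratic. So is $V_i'^\perp\cdot(\Phi_i-\xi)$. After division by $\eps^2$, these terms have Lipschitz constant $\lesssim\delta^6\delta^{-1/2}$.
\item The power series of $\kappa_{ij}$ starts at order two and converges in $[\cdot]_m$. The corresponding term in $\eps^{-2}\cN_i$ is $\lesssim1$. It depends on $\mathbf x$ only through $\delta\zeta$, $\chi$ and $f$, so its Lipschitz constant is $\lesssim\delta$.
\item The terms $\eps^{-2}\Sigma_i$ and $\nu\eps^{-2}\cH_i^\sharp$ vanish at $\mathbf x=0$. Their Lipschitz constants are $\lesssim\delta$ and $\lesssim\nu$, the first one by (N1).
\item The function $q_i$ vanishes at $\chi_i=0$. So does its differential in $\chi_i$, because $\{\chi_i,\cL F_i\}-\cL\{\chi_i,F_i\}$ is nonradial. Thus $\eps^{-2}q_i$ has Lipschitz constant $\lesssim\delta^5$.
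\item The right-hand side of \eqref{it3} is $\lesssim\delta^3$, with Lipschitz constant $\lesssim\delta^6$. Solving for $\zeta_i^+$ costs a factor $\lesssim\delta^{-2}$.
\end{itemize}
This proves \eqref{contr}.

\medskip\noindent{\bf Step 3:} {\sl Iteration.} Let $\mathbf x^j=\cT^j0$. By \eqref{contr} and induction, the iterates stay in the ball for $j\le n$, and
\[
 |\mathbf x^n|_{2n}\lesssim1,\qquad |\mathbf x^n-\mathbf x^1|_{2n}\lesssim\delta,\qquad |\mathbf x^n-\mathbf x^{n-1}|_{2n}\lesssim\delta^{(n-1)/2}.
\]
We take $\mathbf x=\mathbf x^n$. The last quantity above is negligible, so $\mathbf x$ solves \eqref{it1}--\eqref{it3} up to $\eps^2$ times negligible errors. This gives (i) and (iii), and \eqref{it2} gives the bound on $\dot b_i$.

On $D_L$ the cutoffs in \eqref{it1} only produce the term $\alpha_i\Delta^{-1}(b_0(1-c_{2L})\vartheta_i)$, which is negligible in $C^1$. Hence $P_{\ne}\cH_i^\flat-\nu\cH_i^\sharp$ is negligible in $C^1(D_L)$. In view of \eqref{res}, this gives (ii) with $\Omega_i=r^{-1}\partial_rP_0\cH_i^\flat$.

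Finally, $|W_i-G+b_0\partial_\theta\chi_i-Gf_i|\lesssim\eps^4e^{-r^2/5}$. The first iterate has $f_i=0$. By the mean value property, it is computed from
\[
 \cN_i(0)=-\frac{\eps^2}{4\pi}\sum_{j\ne i}\alpha_j\Re\,(\xi/Z_{ij})^2
\]
up to an error $\lesssim\delta\eps^2$. The cutoffs have a negligible effect on $b_0\partial_\theta\chi_i$ in $L^1_p$, by Lemma~\ref{spec}(a). Thus (iv) follows from \eqref{adef}.
\end{proof}

\section{Control of the remainder}\label{sec4}

\subsection{The action estimate}

We first study a linear problem in $L^2(\R^2;\mathbb C)^N$, whose norm is denoted by $\|\cdot\|$. Let
\[
 H=-\Delta+\frac{r^2}{16}-\frac7{16},\qquad s_i={\rm sign}\,\alpha_i,\qquad J=\diag(s_i\partial_\theta),\qquad \Theta=\max(1,|\partial_\theta|).
\]
On nonradial functions $J=iS\Theta$, where $S$ is self-adjoint and $S^2=1$. Let $\Pi$ be the orthogonal projection, in each component, onto the orthonormal functions $\sqrt{b_0}\,\xi_1$ and $\sqrt{b_0}\,\xi_2$, and let $Q=1-P_0-\Pi$. All these operators commute. We have $H\ge\Theta/16$ and $H\Pi=\frac9{16}\Pi$.

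Let $\cV$ be the form domain of $H$, with $\|u\|_\cV=\|H^{1/2}u\|$, and define
\[
 |u|_\pm=\|\Theta^{-1/2}H^{\pm1/2}u\|.
\]
The weight $\Theta^{-1/2}$ is the one corresponding to the wave action. We have
\begin{equation}\label{emb}
 \|u\|\le4|u|_+,\qquad |Ju|_-\le4\|u\|,\qquad |u|_-\le\|u\|_{\cV'}.
\end{equation}
For functions of $\sigma\in\R$, we write $\|\cdot\|_\pm$ and $\|\cdot\|_0$ for the $L^2_\sigma$ norms of $|\cdot|_\pm$ and $\|\cdot\|$.

With $\cK_0=\sqrt{b_0}\,\Delta^{-1}\sqrt{b_0}$ and $\tilde\Omega=\max(\Omega,\Omega(L))$, we set
\[
 A_0=Q\,\diag\bigl(|\alpha_i|(\tilde\Omega+\cK_0)\bigr)\,Q .
\]
This operator commutes with $J$ and $S$. For $u=Qu$ and $\lambda=L^{-3}$, we have
\begin{equation}\label{A0}
 \langle A_0u,u\rangle\ge\lambda\|u\|^2,\qquad \Re\langle A_0u,Hu\rangle\ge\lambda\|u\|_\cV^2-C\|u\|_\cV\|u\|.
\end{equation}
The first bound follows from Lemma~\ref{spec}(a). The second holds because $\tilde\Omega$ is Lipschitz and $\cK_0$ maps $L^2$ into $\cV$. Finally, let $k_1(\sigma)=e^{-9\nu\sigma/16}k(\sigma)$, $\beta=\delta^{5/2}$ and $\mu=\delta L^2$. The word frequency refers to the Fourier variable $\tau$ dual to $\sigma$.

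\begin{proposition}\label{action}
Let $B(\sigma)=B^{\rm loc}(\sigma)+B^{\rm nl}(\sigma)$, where both terms are self-adjoint and have frequencies in $[-\mu,\mu]$. Assume that $B^{\rm loc}$ commutes with $\partial_\theta$ and has norm at most $\beta$ on $L^2$ and on $\cV$, and that $\|B^{\rm nl}\|_{L^2\to\cV}\le\beta$. Let $\cR:L^2_\sigma L^2\to L^2_\sigma\cV$ have norm at most $\beta$, and assume that its range consists of functions with frequencies in $[-2\mu,2\mu]$. If $\|y\|_+<\infty$ and
\begin{equation}\label{lin}
 \cP y:=\dot y+J(A_0+B)y+\nu Hy+\gamma k_1*\Pi y+J\cR y=g\qquad\hbox{on }\R,
\end{equation}
then $\nu\|y\|_+\le C\|g\|_-$.
\end{proposition}

\begin{proof}
We may assume that $\|g\|_-\le\nu$, and we must bound $Y=\|y\|_+$ by a constant.

\medskip\noindent{\bf Step 1:} {\sl The radial part.} The function $y_0=P_0y$ solves $\dot y_0+\nu Hy_0=P_0g$. Hence $\|y_0\|_+\le1$ and $\|\dot y_0\|_-\le2\nu$. By symmetry, $B^{\rm nl}$ maps $\cV'$ into $L^2$ with norm at most $\beta$. Since $P_{\ne}B^{\rm loc}y_0=0$, we deduce that
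\begin{equation}\label{By0}
 \hbox{the part of $P_{\ne}By_0$ with frequencies $|\tau|\ge2\mu$ has norm }\|\cdot\|_0\le2\nu\beta/\mu\le2\nu.
\end{equation}
The nonradial part $u=y-y_0$ satisfies
\begin{equation}\label{ueq}
 \cM(\tau)\hat u=P_{\ne}\hat g-J\hat\pi,\qquad \cM(\tau)=i\tau+JA_0+\nu H+\gamma\hat k_1(\tau)\Pi,
\end{equation}
where $\pi=P_{\ne}(By+\cR y)$. By \eqref{emb}, $\|\pi\|_+\le C\beta Y$.

\medskip\noindent{\bf Step 2:} {\sl The nonresonant part.} Let $\mathsf E(\tau)=P_{\ne}$ if $|\tau|\le\lambda/2$. Otherwise, let $\mathsf E(\tau)$ be the projection onto the nonradial modes on which $\tau S>0$. It commutes with $\cM(\tau)$. We claim that, for $a$ in its range,
\begin{equation}\label{ell}
\begin{gathered}
 \|\cM^{-1}Ja\|\le C\gamma^{-1}\|a\|,\qquad |\cM^{-1}Ja|_+\le C\gamma^{-2}|a|_+,\\
 \nu|\cM^{-1}a|_++(\nu\gamma)^{1/2}\|\cM^{-1}a\|\le C|a|_- .
\end{gathered}
\end{equation}
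On the range of $\Pi$ all norms are equivalent, and $\cM$ is a scalar of modulus at least $\gamma/2$, by \eqref{delay} at the point $\tau-9i\nu/16$. On the range of $Q$, consider a mode on which $J=im$, with $m\ne0$. Then $\tau/m\ge-\lambda/2$ and
\[
 (im)^{-1}\cM=\tau/m+A_0-i\nu H/m.
\]
Hence \eqref{A0} gives
\[
 \Re\langle(im)^{-1}\cM v,v\rangle\ge\tfrac\lambda2\|v\|^2,\qquad \Re\langle(im)^{-1}\cM v,Hv\rangle\ge\tfrac\lambda2\|v\|_\cV^2-C\|v\|_\cV\|v\|,
\]
while $\Re\langle\cM v,v\rangle=\nu\|v\|_\cV^2$.

If $\cM v=Ja$, we obtain $\|v\|\le2\lambda^{-1}\|a\|$, and then $\|v\|_\cV\le C\lambda^{-2}\|a\|_\cV$. If $\cM v=a$, we obtain $\nu\|v\|_\cV\le\|a\|_{\cV'}$, and then $\lambda\nu\|v\|^2\le2|m|^{-1}\|a\|_{\cV'}^2$. Summing over the modes and using $\gamma\le\lambda$, we arrive at \eqref{ell}. In particular,
\begin{equation}\label{Eu}
 \|\mathsf Eu\|_+\le C+C\gamma^{-2}\beta Y,\qquad\hbox{where }\gamma^{-2}\beta\lesssim\delta^{1/2}.
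\end{equation}

\medskip\noindent{\bf Step 3:} {\sl The spectral gap.} Let $a_j$ be the norm $\|\cdot\|_0$ of the part of $u$ with frequencies $j\mu\le|\tau|<(j+1)\mu$. The operator $B$ shifts frequencies by at most $\mu$. If $j\ge3$ and $(j+1)\mu\le\lambda/2$, we thus deduce from \eqref{By0}--\eqref{ell} that
\[
 a_j\le C\gamma^{-1}\beta\,(a_{j-1}+a_j+a_{j+1})+C(\nu/\gamma)^{1/2}.
\]
Here $C\gamma^{-1}\beta\le1/6$. Let $j_*=\lceil L^2\rceil+5$, so that $(2j_*+1)\mu\le\lambda/2$. Iterating the inequality $\lceil L^2\rceil$ times, we find
\begin{equation}\label{gap}
 a_{j_*-1}+a_{j_*}\le C\,2^{-L^2}Y+C(\nu/\gamma)^{1/2}.
\end{equation}

\medskip\noindent{\bf Step 4:} {\sl The resonant part.} Let $v$ be the part of $u$ with frequencies $\tau\ge j_*\mu$. Write $v=v_++v_-$, where $Sv_\pm=\pm v_\pm$. We pair \eqref{ueq} with $-S\Theta^{-1}\hat v$, take the real part, and integrate in $\tau$.

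The terms $i\tau$ and $JA_0$ give zero. The term $\nu H$ gives $\nu(\|v_-\|_+^2-\|v_+\|_+^2)$. At these frequencies $\cR y$ vanishes, and $|\hat k_1|\le(C\delta/\mu)^M$ is negligible. The contribution of $g$ is at most $\nu Y$, and that of $y_0$ is at most $C\nu Y$ by \eqref{By0}.

What remains is, up to its sign, the imaginary part of $\int\langle Bu,v\rangle\dd\sigma$. Since $B$ is self-adjoint, $\int\langle Bv,v\rangle\dd\sigma$ is real. The term $\int\langle B(u-v),v\rangle\dd\sigma$ only involves the two shells adjacent to $\tau=j_*\mu$, and is bounded by $C\beta a_{j_*-1}a_{j_*}$. Dividing by $\nu$ and using \eqref{gap}, we get
\[
 \|v_-\|_+^2\le\|v_+\|_+^2+CY+C+o(1)Y^2 .
\]
Now $v_+$ is part of $\mathsf Eu$, and $v_-$ contains the part of $(1-\mathsf E)u$ with positive frequencies. Negative frequencies are treated in the same way, with the multiplier $S\Theta^{-1}$. Together with \eqref{Eu} and Step~1, this yields $Y^2\le C+CY+o(1)Y^2$.
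\end{proof}

\subsection{The initial layer and the tails}\label{tails}

Let $w_i$ be the solution of \eqref{weq}, with the curves $z_i$ of Proposition~\ref{approx}. We set
\[
 v_i=w_i\circ\Phi_i-F_i,\qquad m_i=\int\xi(w_i-W_i)\dd\xi,\qquad \cD(\sigma)=\max_i\|w_i-W_i\|_{L^1_1}.
\]
Since $Z_i-z_i=\eps\int\xi w_i$, property (iii) reads
\begin{equation}\label{ai}
 a_i:=\dot z_i/\eps-V_i=\gamma\eps^{-1}k*(\eps m_i)+\eps\cdot\hbox{negligible}.
\end{equation}
The function $w_i\circ\Phi_i$ is transported by $\nabla^\perp(\cH_i+\cH_i^v)$ and diffused by $\nu\cL_i$, where
\[
 \cH_i^v=\Bigl(\sum_j\alpha_j\Delta^{-1}(w_j-W_j)(\cdot+z_{ij}/\eps)+a_i^\perp\cdot\xi\Bigr)\circ\Phi_i.
\]
Therefore
\begin{equation}\label{veq}
 \dot v_i+\{\cH_i+\cH_i^v,v_i\}+b_i\partial_\theta\cH_i^v-\nu\cL_iv_i=-R_i.
\end{equation}
Let $t_0=\nu^{300}$, $\sigma_0=\nu^{-1}\log t_0$, and $\Gamma=e^{-3r^2/16}$.

\begin{lemma}\label{init}
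For $t\le2t_0$ we have $\cD\le t^{1/2}$, \ $w_i\le C\Gamma$, and $\|G^{-1/2}v_i\|_{L^2}\le Ct^{1/8}$.
\end{lemma}

\begin{proof}
By Theorem~\ref{gal} and Lemma~\ref{cent}, $|\dot Z_i|\le C\eps^2$. By (iii), the difference $e=Z_i-z_i$ then satisfies $|\dot e+\gamma k*e|\lesssim\eps^2$, so that $|e|\lesssim\eps^2/\delta$ by \eqref{delay}. As $w_i=\bar w_i(\cdot-e/\eps)$, we get $\cD\lesssim\eps/\delta$, and hence $\cD\le t^{1/2}$.

It follows that $|U_i-\alpha_iK*G|\le Ct^{1/4}$ for $r\le1/(4\eps)$, and that $|U_i|\le C$ everywhere. Thus $|\xi\cdot U_i|\le\nu^2(1+r^2)$ on $\R^2$. Since $\cL\Gamma=(\frac14-\frac3{64}r^2)\Gamma$, we obtain
\[
 (U_i\cdot\nabla-\nu\cL)\Gamma\ge\nu\Gamma\qquad\hbox{for }r\ge6.
\]
By Lemma~\ref{dec}, $w_i\le K_1\Gamma$ at all times $t'\le2t_0$, for some $K_1$ depending on $\nu$. The maximum principle in $\{r\ge6\}$ gives $w_i\le(C+K_1t'/t)\Gamma$ for $t\ge t'$, and we let $t'\to0$.

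Finally $|v_i|\le C\Gamma$, so that $\int G^{-1}v_i^2\le C\|v_i\|_{L^1}^{1/2}(\int G^{-2}\Gamma^3)^{1/2}\le Ct^{1/4}$.
\end{proof}

We now make the bootstrap assumption
\begin{equation}\label{boot}
 \cD(\sigma)\le\nu^4\qquad\hbox{for all }\sigma\le\sigma_1,
\end{equation}
where $\sigma_0+2\le\sigma_1\le\sigma_T$. Then $|\nabla\cH_i^v|\le C\nu^2$ and $|U_i|\le C$. By (ii), the divergence-free field $U_i'=\nabla^\perp(\cH_i+\cH_i^v)-\Omega_i\xi^\perp$ satisfies
\begin{equation}\label{Up}
 |U_i'|\lesssim\nu\delta\qquad\hbox{on }D_L.
\end{equation}

\begin{lemma}\label{tail}
Under \eqref{boot} and for $\sigma\le\sigma_1$, the function $v_i$ is negligible in $L^\infty\cap L^1_p$ outside $D_{L/4}$, for every $p$. Moreover $G^{-1/2}v_i$ is negligible on $D_{L/2}\setminus D_{L/4}$.
\end{lemma}

\begin{proof}
For $t\le t_0$ this follows from Lemma~\ref{init}. Let $\Gamma_1=e^{-\phi(r)}$, where $\phi(0)=0$ and $\phi'=\frac38r\,\psi(r/L)$. Here $\psi$ is a fixed smooth nonincreasing function, equal to $1$ on $[0,\frac12]$ and to $0$ on $[1,\infty)$. Then $\Gamma_1\ge\Gamma$, with equality on $D_{L/2}$, and $\Gamma_1$ is constant outside $D_L$. We compute
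\[
 \cL\Gamma_1/\Gamma_1=\phi'^2-\tfrac r2\phi'-\Delta\phi+1\le C.
\]
By (i) and \eqref{Up}, the function $C(t/t_0)^C\Gamma_1$ is a supersolution of the equation for $w_i\circ\Phi_i$. Starting from Lemma~\ref{init} at time $t_0$, we get $|v_i|\le\nu^{-C}\Gamma_1$. This proves the pointwise statements.

Since $|U_i|\le C$, equation \eqref{weq} gives, for $q\ge2$ and $\mathsf m_q=\int(1+r^2)^{q/2}w_i$,
\[
 \dot{\mathsf m}_q\le-\tfrac{q\nu}4\,\mathsf m_q+C_q\nu^{1-q}.
\]
Hence $\mathsf m_q\le C_q\nu^{-q}$. Interpolating with the pointwise bound gives the statement in $L^1_p$.
\end{proof}

\subsection{End of the proof of Theorem~\ref{main}}

Fix a smooth radial cutoff $c_0$, equal to $1$ on $D_{L/4}$ and supported in $D_{L/2}$, with bounded derivatives. Fix also a smooth function $\varrho(\sigma)$, equal to $0$ for $\sigma\le\sigma_0$ and to $1$ for $\sigma\ge\sigma_0+1$. For $\sigma\le\sigma_1$ we define
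\[
 y_i=|\alpha_i|^{1/2}\,t^{-1/16}\varrho\,c_0\,b_i^{-1/2}v_i .
\]
The factor $t^{-1/16}$ and the length of $[\sigma_0,\sigma_T]$ are bounded by powers of $1/\nu$, so they do not affect negligible terms.

\medskip\noindent{\bf Step 1:} {\sl The equation for $y$.} We multiply \eqref{veq} by the factor defining $y_i$, and we show that
\begin{equation}\label{yeq}
 \cP y=Ey+g\quad\hbox{for }\sigma\le\sigma_1,\qquad |Ey|_-\lesssim\nu\delta\,|y|_+,\qquad \|g\|_-\le Ct_0^{1/16},
\end{equation}
where $\cP$ has the form \eqref{lin}.

\smallskip\noindent{\sl a) Diffusion and transport.} We have $G^{-1/2}\cL G^{1/2}=\frac1{16}-H$, and the constant $\frac1{16}$ cancels with the derivative of $t^{-1/16}$. We put into $E$ the terms coming from $\dot b_i$, from $\div(U_i'v_i)$, and from $\nu(b_i^{-1/2}\cL_ib_i^{1/2}-G^{-1/2}\cL G^{1/2})$. They have the form
\[
 \div(a\nabla y_i)+\div(a'y_i)+a''y_i,
\]
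where $a,\partial_\theta a,a',a''$ are $\lesssim\nu\delta$ on $D_L$. The last two terms are estimated by \eqref{emb}.

For the first one, multiplication by $a$ is bounded for the norms $\|\cdot\|$ and $\|\Theta\,\cdot\|$. By interpolation and duality it is bounded for $\|\Theta^{-1/2}\cdot\|$. Since $\nabla$ shifts the angular index by $\pm1$, we also have $\|\Theta^{-1/2}\nabla y\|\le C|y|_+$ and $|\div f|_-\le C\|\Theta^{-1/2}f\|$. This gives the bound on $E$.

The commutators with $c_0$, written in divergence form, are negligible in $\cV'$ by Lemma~\ref{tail}. The term $R_i$ is negligible by (ii). The term containing $\dot\varrho$ is $O(t_0^{1/16})$ by Lemma~\ref{init}. These terms go into $g$.

\smallskip\noindent{\sl b) The nonlocal term.} By Lemma~\ref{tail}, we may replace $v_j$ by $c_0^2v_j$ in $\nabla\cH_i^v$, up to negligible errors. Leaving aside the term $a_i$, we find that $\Omega_i\partial_\theta v_i+b_i\partial_\theta\cH_i^v$ becomes $J(\diag(s_i\Omega_i)+\cK)y$. Here $\cK$ has the kernel
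\[
 \frac{s_is_j|\alpha_i\alpha_j|^{1/2}}{2\pi}\,(c_0b_i^{1/2})(\xi)\,\cK_{ij}(\xi,\eta)\,(c_0b_j^{1/2})(\eta),
\]
with
\[
 \cK_{ii}=\log|\Phi_i(\xi)-\Phi_i(\eta)|,\qquad \cK_{ij}=\log\Bigl|1+\eps\,\frac{\Phi_i(\xi)-\Phi_j(\eta)}{z_{ij}}\Bigr|\quad(j\ne i).
\]
We have dropped a constant in $\cK_{ij}$, which is killed by $\partial_\theta$. This kernel is symmetric. We set
\[
 B^{\rm loc}=c_L\diag(s_i\Omega_i-|\alpha_i|\Omega),\qquad B^{\rm nl}=\cK-\diag(|\alpha_i|\cK_0).
\]
We have $\tilde\Omega=\Omega$ on the support of $y$, and $(\tilde\Omega+\cK_0)\Pi=(\tilde\Omega-\Omega)\Pi$ is negligible. The term under study is therefore $J(A_0+B)y$, up to a negligible contribution to $E$.

With $\varphi=\Phi_i-{\rm id}$, we can write
\[
 \cK_{ii}-\log|\xi-\eta|=\Re\log\Bigl(1+\frac{\varphi(\xi)-\varphi(\eta)}{\xi-\eta}\Bigr).
\]
Expand this logarithm and those in $\cK_{ij}$, and use (i). The resulting kernels and their $\xi$-gradients have $\sigma$-derivatives of order $l\le n$ bounded by $L^C\delta^3\,l!\,\delta^l(1+|\xi-\eta|^{-1})$. Also $b_i/b_0-1$ has norm $[\cdot]_{n+1}\lesssim\delta^6$, and $(1-c_0)\sqrt{b_0}$ is negligible. By Schur's test and (ii), we conclude that
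\begin{equation}\label{Bder}
 \|\partial_\sigma^lB\|\lesssim\delta^3\,l!\,\delta^l,\qquad l\le n,
\end{equation}
in the operator norms of Proposition~\ref{action}.

\smallskip\noindent{\sl c) The feedback term.} By \eqref{ai}, $t^{-1/16}a_i=\gamma k_1*(t^{-1/16}m_i)$ up to a negligible error, and $m_i=\int\Phi_iv_i$. Commuting $\varrho$ with the convolution produces a term supported in $[\sigma_0,\sigma_0+\ell+1]$. By Lemma~\ref{init} it can be put into $g$. We are left with
\[
 \partial_\theta\Bigl(e_i\cdot\Bigl(\gamma k_1*\int e_iy_i\Bigr)^\perp\Bigr),\qquad e_i=c_0b_i^{1/2}\Phi_i=\sqrt{b_0}\,\xi+e_i',
\]
where $e_i'$ satisfies \eqref{Bder} in $\cV$. If $e_i'=0$, this expression is exactly $\gamma k_1*\Pi y$. The terms containing $e_i'$ define $J\cR y$. This proves \eqref{yeq}.

\medskip\noindent{\bf Step 2:} {\sl Application of the action estimate.} We multiply $B$ and $e_i'$ by $k*\mathbf 1_{(-\infty,\sigma_T]}$. This preserves \eqref{Bder}, changes nothing for $\sigma\le\sigma_T$, and defines $\cP$ on the whole line. The operator $\cP$ is causal, and we extend $y$ to $\sigma>\sigma_1$ by solving $\cP y=0$.

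This is a standard parabolic problem in $\cV\subset L^2\subset\cV'$. Indeed, $JA_0$ and $JB^{\rm loc}$ are skew-symmetric and bounded from $\cV$ to $\cV'$, while the other terms are bounded from $L^2$ to $\cV'$. For large $\sigma$ the coefficients are constant. Then $(1-\Pi)y$ decays exponentially by the $L^2$ energy identity, and so does $\Pi y$ by \eqref{delay}. Hence $\|y\|_+<\infty$.

Next we apply to $B$ and $e_i'$, and to the kernel $k_1$ inside $\cR$, a smooth even frequency cutoff equal to $1$ on $[-\mu/2,\mu/2]$ and supported in $[-\mu,\mu]$. By \eqref{Bder} and Bernstein's inequality, the errors are $\lesssim(Cn\delta/\mu)^n$ in operator norm, which is negligible. The modified operators satisfy the assumptions of Proposition~\ref{action}. Absorbing these errors and the term $Ey$ in the left-hand side, we obtain $\|y\|_+\le C\nu^{-1}t_0^{1/16}$. Since $T\le1/\nu$, it follows from \eqref{emb} and Lemma~\ref{tail} that
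\begin{equation}\label{L2t}
 \int_{\sigma_0+1}^{\sigma_1}\|v_i\|_{L^2}^2\dd\sigma\le C\nu^{-3}t_0^{1/8}\le\nu^{34}.
\end{equation}

\medskip\noindent{\bf Step 3:} {\sl Conclusion.} On the whole plane, $R_i$ and $b_i\partial_\theta\cH_i^v$ are $\lesssim1$ in $L^2$, and $\int v_i\cL_iv_i\le\frac12\|v_i\|_{L^2}^2$. By \eqref{veq} we thus have $\frac{\rm d}{{\rm d}\sigma}\|v_i\|_{L^2}\lesssim1$. Together with \eqref{L2t}, this gives $\|v_i(\sigma)\|_{L^2}^3\lesssim\nu^{34}$ on $[\sigma_0+2,\sigma_1]$. Using Lemma~\ref{tail}, we find on that interval
\begin{equation}\label{final}
 \|w_i-W_i\|_{L^1_p}\le\nu^{10},
\end{equation}
for any fixed $p$ and small $\nu$. With Lemma~\ref{init}, this strictly improves \eqref{boot}. By continuity, \eqref{final} holds up to $\sigma_T$.

The function $G+\eps^2\cW_i$ has zero first moments. By (iv) and \eqref{final}, the shift $(Z_i-z_i)/\eps=\int\xi w_i$ between $w_i$ and $\bar w_i$ is therefore $\lesssim\delta\eps^2+\nu^{10}$. For $t\ge c_*$ we have $\eps^2\ge c_*\nu$, and we conclude that
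\[
 \|\bar w_i-G-\eps^2\cW_i\|_{L^1_p}\le C\eps^2/L.
\]
This proves \eqref{refined} and, with Lemma~\ref{cent}, both bounds in \eqref{concl}. \qed

\section{The dipole on the diffusive time scale}\label{sec5}

The proof of Theorem~\ref{dip} uses no asymptotic expansion. By \eqref{dom}, the solution dissipates energy no faster than two isolated Oseen vortices. On the other hand, at fixed impulse, such a pair almost maximizes the energy among the vorticities allowed by \eqref{dom}.

The variational stability of inviscid vortex pairs goes back to \cite{BNL}, and energy deficits are used in \cite{Me} to confine inviscid vortices. The lemma below is a nonlinear form of the Arnold stability of the Gaussian studied in \cite{GS}.

\subsection{Stability of the Gaussian}

Let $e(w)=-\frac12\int w\,\Delta^{-1}w$ and $G^\zeta=G(\cdot-\zeta)$. We write $w\prec G$ if $\int_Ew\le{\sf M}(|E|)$ for all $E$, where ${\sf M}(s)=1-e^{-s/(4\pi)}$.

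\begin{lemma}\label{stab}
There are $\eta_0,c,C>0$ with the following property. Let $w\prec G$ be a probability density such that $\int\log(2+r)|w-G|\le\eta_0$. Then there is $\zeta$ with $|\zeta|\le1$ such that $P=\int\Psi(\cdot-\zeta)(w-G^\zeta)$ satisfies
\begin{gather}
 e(G)-e(w)\ge cP\ge0,\qquad \|w-G^\zeta\|_{L^1}\le CP^{1/2},\label{st1}\\
 \Bigl|\int\phi\,(w-G^\zeta)\Bigr|\le P+C\int\phi^2e^{-cr^2}\qquad\hbox{whenever }|\phi|\le1.\label{st2}
\end{gather}
\end{lemma}

\begin{proof}
The function $\zeta\mapsto\int\Psi(\cdot-\zeta)w$ is uniformly close, on the unit disk, to $\int\Psi(\cdot-\zeta)G$, which has a strict minimum at $0$. It therefore has a critical point $\zeta$, which tends to $0$ with $\eta_0$. After a translation, we may assume that $\zeta=0$ and $\int w\nabla\Psi=0$.

Write $G=g(\Psi)$, and extend $g$ by the constant $G(0)$ below $\Psi(0)$. Then $g$ is nonincreasing, and $-g'(\Psi)=h$. Since $w\prec G$, we have $\int_Ew\le g(s)|E|+\int(G-g(s))_+$ for all $E$ and $s$. For bounded $\phi$, this gives
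\[
 \int_{\{\Psi-\phi<s\}}w-\int_{\{\Psi<s\}}G\le g(s)\bigl(|\{\Psi-\phi<s\}|-|\{\Psi<s\}|\bigr).
\]
Integrating over $s\in\R$, we get $\int\phi w-P\le\int\!\int_{\Psi-\phi}^\Psi g(s)\dd s\dd\xi$. If $|\phi|\le\kappa\le1$, it follows that
\begin{equation}\label{dual}
 \int\phi\,(w-G)\le P+\frac12\int h_\kappa\phi^2,\qquad h_\kappa=\sup_{|s|\le\kappa}|g'(\Psi+s)|.
\end{equation}
As $\Psi\sim\frac1{2\pi}\log r$ at infinity, we have $h_\kappa\le Ce^{-cr^2}$, and $h_\kappa\le h+o(1)e^{-cr^2}$ as $\kappa\to0$. This proves \eqref{st2}. The choice $\phi=0$ gives $P\ge0$, and $\phi=P^{1/2}\,{\rm sign}(w-G)$ gives the $L^1$ bound.

Now take $\phi=-\Delta^{-1}(w-G)+{\rm const}$, normalized so that $\int h\phi=0$. Since $w-G$ is bounded and has zero mean, the inequality
\[
 \Bigl|\log\frac{|\xi-\eta|}{1+|\xi|}\Bigr|\le C\log(2+|\eta|)+\log_+\frac1{|\xi-\eta|}
\]
shows that $\|\phi\|_{L^\infty}\to0$ as $\eta_0\to0$. Moreover $\int h\phi\nabla\Psi=\int w\nabla\Psi=0$, because $\Delta\nabla\Psi=-h\nabla\Psi$. By Lemma~\ref{spec}(b) and the Poincar\'e inequality with Gaussian weight, $\int h_\kappa\phi^2\le\theta_1\|\nabla\phi\|_{L^2}^2$ for some $\theta_1<1$, if $\eta_0$ is small. Then \eqref{dual} gives $(1-\theta_1/2)\|\nabla\phi\|^2_{L^2}\le P$. Hence
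\[
 e(G)-e(w)=P-\tfrac12\|\nabla\phi\|_{L^2}^2\ge\frac{1-\theta_1}{2-\theta_1}\,P.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem~\ref{dip}}

We take $\alpha=d=1$. It suffices to consider $\eps=\sqrt{\nu t}\le\eps_0$ for a small universal $\eps_0$, since the left-hand side is at most $4$.

The vorticity is odd in $x_1$, and it is nonnegative for $x_1>0$ by the maximum principle. Its restriction $\rho$ to that half-plane satisfies $0\le\rho\le\rho_1$ and $\int x_1\rho=\frac12$. With $\bar y=(-y_1,y_2)$, let
\[
 E_+(\rho)=\frac1{4\pi}\iint\log\frac{|x-\bar y|}{|x-y|}\,\rho(x)\rho(y)\dd x\dd y.
\]
The energy identity and Lemma~\ref{dec} give
\[
 \frac{\rm d}{{\rm d}t}E_+=-\nu\|\rho\|_{L^2}^2\ge-\frac1{8\pi t}=\frac{\rm d}{{\rm d}t}\,e(G_t),
\]
and $E_+-e(G_t)\to0$ as $t\to0$. Therefore
\begin{equation}\label{Elow}
 E_+(\rho)\ge e(G)+\frac1{4\pi}\log\frac1\eps .
\end{equation}
For $Z=(\frac12,y)$, let $w(\xi)=\eps^2\rho(Z+\eps\xi)$, extended by zero, and set
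\[
 \cD(t)=\inf_y\int\log\bigl(2+\min(r,1/\eps)\bigr)|w-G|\dd\xi+\Bigl(1-\int\rho\Bigr)\log\frac1\eps .
\]
This function is continuous, and it tends to $0$ as $t\to0$ by Lemma~\ref{dec}. We fix a small $\eta_1\ll\eta_0$ and a time at which $\cD<\eta_1$, and we choose $y$ accordingly. We shall prove the desired estimate at that time, together with $\cD\le C\eps$. By continuity, this implies the theorem.

\medskip\noindent{\bf Step 1:} {\sl Localization.} Let $a\le1/8$ be a small constant to be chosen, and take $\eps_0\ll a^2$. Let $R=a/\eps$, and split $\rho=\rho_{\rm in}+\rho_{\rm out}$ according to whether $|x-Z|\le a$. We set
\[
 m=1-\int\rho_{\rm in},\qquad I_{\rm out}=\int x_1\rho_{\rm out}.
\]
The bound on $\cD$ shows that $m$, and the mass of $\rho$ outside the disk $|x-Z|\le a/2$, are at most $C\eta_1/\log(1/\eps)$.

The kernel of $E_+$ is positive, and $|x-\bar y|/|x-y|\le1+2x_1/|x-y|$. Let $x$ be in the support of $\rho_{\rm out}$. Separating the regions $|x-y|\ge a/2$, $\eps\le|x-y|<a/2$ and $|x-y|<\eps$, and using $\rho\le\eps^{-2}$, we find
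\[
 \frac1{2\pi}\int\log\frac{|x-\bar y|}{|x-y|}\,\rho(y)\dd y\le C_a+C\log(1+x_1)\le C_a+\frac{x_1}{4\pi}.
\]
Hence
\begin{equation}\label{Eout}
 E_+(\rho)\le E_+(\rho_{\rm in})+C_am+I_{\rm out}/(4\pi).
\end{equation}

We restore the missing mass by setting $w'=w\mathbf 1_{D_R}+m\,e^{R^2/4}G\,\mathbf 1_{D_R^c}$. Then $w'\prec G$. Indeed, $\int_{E\cap D_R}w={\sf M}(s)$ for some $s\le|E\cap D_R|$, and $m\le1-{\sf M}(s)$. Consequently
\[
 \int_Ew'\le{\sf M}(s)+(1-{\sf M}(s))\,{\sf M}(|E\setminus D_R|)={\sf M}(s+|E\setminus D_R|)\le{\sf M}(|E|).
\]
Lemma~\ref{stab} thus applies to $w'$, and provides $\zeta$ and $P$.

The added mass is radial and located at $r=R+O(1/R)$. By Newton's theorem,
\begin{equation}\label{ein}
 e(\rho_{\rm in})=e(w')+\frac1{4\pi}\log\frac1\eps+O_a(m).
\end{equation}
Let $\mathsf d(s)=\int_{|\xi-\zeta|<s}(G^\zeta-w')$. Then $\mathsf d\ge0$ and $P=\int_0^\infty\Psi'(s)\mathsf d(s)\dd s$. Since $\mathsf d(s)\ge m-e^{-R/4}$ for $\sqrt R\le s\le R-1$, we obtain
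\begin{equation}\label{mP}
 m\log(1/\eps)\le CP+\eps^4 .
\end{equation}

\medskip\noindent{\bf Step 2:} {\sl The interaction energy.} For $x=Z+\eps\xi$ and $y=Z+\eps\eta$, we have $x-\bar y=(1,0)+q$, where $q=\eps(\xi_1+\eta_1,\xi_2-\eta_2)$. Define
\[
 \Lambda(\xi,\eta)=\log|(1,0)+q|-q_1\quad\hbox{on }D_R\times D_R,\qquad \Lambda=0\quad\hbox{elsewhere}.
\]
Then $|\Lambda|\le C\min(a^2,\eps^2(|\xi|^2+|\eta|^2))$, and $\Lambda$ is harmonic in each variable on $D_R\times D_R$. By the mean value property,
\[
 \iint\Lambda\,G^\zeta\otimes G^\zeta\le\log(1+2\eps\zeta_1)-2\eps\zeta_1+C_a\eps^4\le C_a\eps^4.
\]
In $\iint\Lambda\,w'\otimes w'$, the term quadratic in $w'-G^\zeta$ is at most $Ca^2P$, by \eqref{st1}. The linear term is at most $Ca^2P+C_a\eps^4$, by \eqref{st2} applied to $\phi=(Ca^2)^{-1}\int\Lambda(\cdot,\eta)G^\zeta(\eta)\dd\eta$. Since $q_1=x_1+y_1-1$ and $\int x_1\rho_{\rm in}=\frac12-I_{\rm out}$, we also have
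\[
 \iint q_1\,\rho_{\rm in}\otimes\rho_{\rm in}=(1-m)(m-2I_{\rm out}).
\]
Using $m\le1/4$, we arrive at
\[
 E_+(\rho_{\rm in})-e(\rho_{\rm in})\le Ca^2P+C_a\eps^4+m-3I_{\rm out}/(8\pi).
\]

\medskip\noindent{\bf Step 3:} {\sl Conclusion.} Combining the last inequality with \eqref{Elow}--\eqref{ein} and \eqref{st1}, we get
\[
 cP+I_{\rm out}/(8\pi)\le Ca^2P+C_am+C_a\eps^4.
\]
We choose first $a$, and then $\eps_0$, small enough. In view of \eqref{mP}, this yields
\[
 P+I_{\rm out}+m\log(1/\eps)\le C\eps^4.
\]
In particular $\|w-G^\zeta\|_{L^1}\le C\eps^2$.

The impulse identity now reads $\eps\int_{D_R}\xi_1w'=m/2-I_{\rm out}=O(\eps^4)$. Applying \eqref{st2} with $\phi=\eps^2\xi_1\mathbf 1_{D_R}$, we deduce that $|\zeta_1|\le C\eps^2$. Replacing $y$ by $y+\eps\zeta_2$, we obtain $\|w-G\|_{L^1}\le C\eps^2$, which is the desired estimate by odd symmetry. Finally $\cD\le C\eps^2\log(1/\eps)\le C\eps$, and this closes the continuity argument. \qed

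\section{Appendix}\label{app}

\noindent{\bf Proof of Lemma~\ref{cent}.} The self-induced velocity does not move the center, so
\[
 Z_i'=\sum_{j\ne i}\alpha_j\iint K\bigl(Z_{ij}+\eps(\xi-\eta)\bigr)\bar w_i(\xi)\bar w_j(\eta)\dd\xi\dd\eta.
\]
Replace $K$ by a smooth kernel $\tilde K$ with bounded derivatives, equal to $K$ for $|x|\ge\frac12$. The mass of each profile outside $D_{1/(4\eps)}$ is $O(\eps^5)$, and $|K|*\rho_j\le C/\eps$. The error is therefore $O(\eps^4)$.

By the mean value property, the integral of $\tilde K$ against $G\otimes G$ equals $K(Z_{ij})$ up to an exponentially small error. The difference $\bar w_i\otimes\bar w_j-G\otimes G$ has zero mass and zero first moments, and its absolute second moments are $O(\eps^2)$. By Taylor's formula it contributes $O(\eps^4)$. \qed

\bigskip\noindent{\bf Proof of Lemma~\ref{spec}.} Consider the nonnegative quadratic form
\[
 {\sf T}(f)=-\int\sqrt h\,f\,\Delta^{-1}(\sqrt h\,f)\qquad\hbox{on }\Bigl\{f\in L^2:\int\sqrt h\,f=0\Bigr\}.
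\]
On the angular mode $m\ne0$ it is given by the positive Hilbert-Schmidt kernel
\[
 \frac1{2|m|}\Bigl(\frac{\min(r,r')}{\max(r,r')}\Bigr)^{|m|}\sqrt{h(r)h(r')}\,.
\]
For $|m|=1$, the positive function $\sqrt h\,\Psi'$ is an eigenfunction with eigenvalue $1$. By the Perron-Frobenius theorem this eigenvalue is the largest one, and it is simple. For $|m|\ge2$ the kernel is at most half of that for $|m|=1$, so the norm is at most $1/2$.

For radial $f$, let $s=r^2/4$ and ${\sf m}(s)=\int_{D_r}\sqrt h\,f$. This function vanishes at $0$ and at $\infty$, and
\[
 4\pi{\sf T}(f)=\int_0^\infty\frac{{\sf m}^2}s\dd s,\qquad 4\pi\|f\|_{L^2}^2=\int_0^\infty\frac{{\sf m}'^2}h\dd s.
\]
The positive function ${\sf m}_*=se^{-s}$ satisfies
\[
 -\Bigl(\frac{{\sf m}_*'}h\Bigr)'=\Bigl(1+\frac{e^s-1-s}{s^2}\Bigr)\frac{{\sf m}_*}s\ge\frac32\,\frac{{\sf m}_*}s .
\]
The ground state substitution then gives ${\sf T}(f)\le\frac23\|f\|^2_{L^2}$.

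Altogether, there is $\theta_0<1$ such that ${\sf T}(f)\le\theta_0\|f\|_{L^2}^2$ whenever $f$ is orthogonal to $\sqrt h\,\partial_1\Psi$ and $\sqrt h\,\partial_2\Psi$.

For (a), take $f=\sqrt{b_0\Omega}\,\vartheta$, so that $\int b_0\vartheta\cA\vartheta=\|f\|_{L^2}^2-{\sf T}(f)$. This form is coercive on any closed complement of its two-dimensional kernel, and the condition $\int b_0\xi\vartheta=0$ defines such a complement. For (b), take $f=\sqrt h\,\phi$ and use $\|f\|_{L^2}^2\le{\sf T}(f)^{1/2}\|\nabla\phi\|_{L^2}$. \qed

\bigskip\noindent{\bf Proof of Corollary~\ref{cor}.} Suppose that \eqref{hyp} holds on some interval $[0,T']$, for a fixed $d$, and let
\[
 \mathcal E(z)=-\frac1{2\pi}\sum_{i<j}\alpha_i\alpha_j\log|z_i-z_j|.
\]
From \eqref{concl} and the bound $\bar w_i\le\frac1{4\pi}$, we get
\[
 e(\omega)=\sum_i\alpha_i^2\,e(G_t)+\mathcal E(Z)+O\Bigl(\frac{\sqrt{\nu t}}d\Bigr),\qquad \nu\|\omega\|_{L^2}^2=\frac1{8\pi t}\Bigl(\sum_i\alpha_i^2+O\Bigl(\frac{\nu t}{d^2}\Bigr)\Bigr).
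\]
Integrating the identity $\frac{\rm d}{{\rm d}t}e(\omega)=-\nu\|\omega\|_{L^2}^2$ from $t=0$, we find that $|\mathcal E(Z(t))-\mathcal E(x)|\le1$ on $[0,T']$, if $\nu$ is small.

If $N=2$, this bounds $|Z_{12}|$ from below. If all $\alpha_i$ are positive, we also have
\[
 \sum_i\alpha_i|Z_i|^2\le\int|x|^2\omega=\sum_i\alpha_i|x_i|^2+4|\alpha|\nu t.
\]
The distances are then bounded from above, and the bound on $\mathcal E$ bounds them from below. Negative circulations are treated in the same way.

In both cases the lower bound, say $2d_*$, depends only on $(\alpha_i)$ and $(x_i)$. We take $d=d_*$. By continuity, the separation condition in \eqref{hyp} cannot fail before the time $T$ in the statement. \qed

\end{document}
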